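\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\PP{\mathbb P}
\def\sA{\mathcal A}\def\sN{\mathcal N}\def\BB{\mathbb B}\def\x{\mathbf x}
\def\ord{\operatorname{ord}}\def\supp{\operatorname{supp}}

\title{Frobenius structure and $p$-adic zeta values for toric families at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Beukers and Vlasenko expressed the Frobenius constants of the simplicial and hyperoctahedral Calabi--Yau families through $p$-adic zeta values, for large $p$ and, in the second case, under an irreducibility hypothesis. We prove such a formula for every Picard--Fuchs operator of MUM type attached to a toric Calabi--Yau complete intersection and an ample class, in every dimension and for every prime. We also prove their irreducibility conjecture, and we determine exactly the primes at which their two Frobenius structures are integral.
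\end{abstract}
\maketitle

\section{Introduction and main results}

Let $p$ be a prime and $\theta=t\frac d{dt}$. An operator $L=\theta^n+a_1\theta^{n-1}+\dots+a_n$ with $a_j\in\Q(t)$ is of \emph{MUM type} if all $a_j(0)=0$. We identify operators that differ by a left factor in $\Q(t)^\times$. The standard basis of solutions $y_0,\dots,y_{n-1}$ is obtained from the unique solution
\[
I(t,x)=\sum_{i=0}^{n-1}y_i(t)x^i=t^x(1+O(t))
\]
with coefficients in $\Q[x]/(x^n)$. Since $\theta^j(I(t^p,x/p))=t^x(x^j+O(t))$, every $\alpha(x)=1+\alpha_1x+\dots$ in $\Q_p[x]/(x^n)$ determines a unique $\sA=\sum_{j<n}A_j(t)\theta^j$ with $A_j\in\Q_p[[t]]$ such that
\begin{equation}\label{frob}
\sA\big(I(t^p,x/p)\big)=\alpha(x)I(t,x),\qquad\text{that is,}\qquad \sA(y_i(t^p))=p^i\sum_{j\le i}\alpha_jy_{i-j}(t).
\end{equation}
One has $A_j(0)=\alpha_j$. The problem is to find constants for which the $A_j$ are $p$-adic analytic elements.

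\begin{definition}
We call $\sA$ a Frobenius structure over a ring $R$ if all $A_j\in R$. A series $A\in\Q_p((t))$ is overconvergent if $QA=\sum_{k\ge1}P_k/D^k$, where $0\ne Q\in\Q_p[t]$, $D\in1+t\Z_p[t]$, and the $P_k\in\Q_p[t]$ have degree $O(k)$ and exponentially decreasing Gauss norm. If all $A_j$ are overconvergent, we call $\sA$ an overconvergent Frobenius structure.
\end{definition}

For $D\in\Z[t]$ with $p\nmid D(0)$, let $R_D\subset\Z_p[[t]]$ be the $p$-adic completion of $\Z[t,1/D]$. Zeta values enter through Morita's gamma function:
\begin{equation}\label{loggamma}
\log\Gamma_p(x)=\Gamma_p'(0)x-\sum_{k\ge3\text{ odd}}\frac{\zeta_p(k)}kx^k\qquad(x\in p\Z_p),
\end{equation}
see \cite[\S1]{BV} and \cite[\S\S11.5--11.6]{Coh}. Candelas, de la Ossa and van Straten \cite[\S4.4]{COS} conjectured that Calabi--Yau operators of order $4$ have $\alpha_1=\alpha_2=0$ and $\alpha_3\in\Q\zeta_p(3)$. Beukers and Vlasenko \cite{BV} suggested that zeta values appear in every order. They proved this for the simplicial family when $p>n+1$, and for the hyperoctahedral family when $p>n$ and $L$ is irreducible.

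Our first theorem concerns general toric families. Let $\PP$ be a projective simplicial toric variety of dimension $m$, with ray generators $v_1,\dots,v_\ell\in\Z^m$ and divisor classes $\xi_i\in H^2(\PP,\Q)$. Take a partition $\{1,\dots,\ell\}=J_1\sqcup\dots\sqcup J_r$ with $r<m$. Let $\varphi_j$ be the function on $\R^m$ that is linear on the cones of the fan, with $\varphi_j(v_i)=1$ for $i\in J_j$ and $\varphi_j(v_i)=0$ otherwise. We assume:
\begin{itemize}
\item[(a)] the classes $E_j=\sum_{i\in J_j}\xi_i$ are nef, and $E=E_1\cdots E_r\ne0$;
\item[(b)] $v=0$ is the only lattice point with $\varphi_j(v)<1$ for all $j$.
\end{itemize}
Condition (b) is automatic for the nef partitions of Batyrev and Borisov, where the $\varphi_j$ are integral. Choose an ample class $H=\sum w_i\xi_i$ with $w_i\in\Z$, and put $n=m-r+1$. The family $\sum_{i\in J_j}t^{w_i}\x^{v_i}=1$, $1\le j\le r$, has the period
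\[
y_0(t)=\sum_{k\in\Z_{\ge0}^\ell,\ \sum k_iv_i=0}\frac{\prod_j\big(\sum_{i\in J_j}k_i\big)!}{k_1!\cdots k_\ell!}\,t^{w\cdot k}.
\]

\begin{theorem}\label{main}
The minimal operator $L\in\Q(t)[\theta]$ annihilating $y_0$ is irreducible of order at least $n$. It is of MUM type if and only if its order is $n$. In that case $L$ has, for every prime $p$, an overconvergent Frobenius structure with constants
\[
\alpha_j=\frac{\int_\PP E\,G\,H^{n-1-j}}{\int_\PP E\,H^{n-1}},\qquad
G=\frac{\prod_j\Gamma_p(E_j)}{\prod_i\Gamma_p(\xi_i)}=\exp\sum_{k\ge3\text{ odd}}\frac{\zeta_p(k)}k\Big(\sum_i\xi_i^k-\sum_jE_j^k\Big).
\]
There is $D\in\Z[t]$ such that this structure is defined over $R_D$ for all but finitely many $p$.
\end{theorem}

Thus $\alpha_j$ is a polynomial of weight $j$ in $\zeta_p(3),\zeta_p(5),\dots$, with rational coefficients independent of $p$. For a smooth threefold $X\subset\PP$ cut out by $E_1,\dots,E_r$ in a smooth $\PP$, we get $\alpha_1=\alpha_2=0$ and $\alpha_3=\zeta_p(3)\chi(X)/\int_XH^3$. Theorem~\ref{general} below gives the whole limiting Frobenius matrix without any MUM or Calabi--Yau condition.

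For the two families of \cite{BV} we find the exact range of primes in which the statements of that paper hold.

\begin{theorem}\label{simp}
Let $n\ge2$, $D=1-((n+1)t)^{n+1}$ and
\[
L=\theta^n-((n+1)t)^{n+1}(\theta+1)\cdots(\theta+n).
\]
For every prime $p$, the series $\alpha(x)=\Gamma_p(x)/\Gamma_p(x/(n+1))^{n+1}$ defines an overconvergent Frobenius structure of $L$ over $R_D[1/p]$. It is defined over $R_D$ if and only if one of the following holds:
\[
\text{\rm(i) } n\le3;\qquad \text{\rm(ii) } p\ge n\text{ and }p\ne n+1;\qquad \text{\rm(iii) } (n+1)^{p-1}\equiv1\pmod{p^2}.
\]
\end{theorem}

Condition (iii) says that $p$ is a Wieferich prime to base $n+1$. For the quintic, $n=4$, integrality fails exactly at $p=3$ and $p=5$.

\begin{theorem}\label{hyper}
Let $n\ge2$. Let $L\in\Z[t][\theta]$ be the operator of order $n$ from \cite[Theorem 1.5]{BV} and \cite[Proposition 6.1]{IN}, which annihilates
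\[
y_0(t)=\sum_{k_1,\dots,k_n\ge0}\frac{(2k_1+\dots+2k_n)!}{(k_1!\cdots k_n!)^2}\,t^{2(k_1+\dots+k_n)}
\]
and has leading coefficient $D$ with $D(0)=1$. Then $L$ is irreducible. For every prime $p$, the series $\alpha(x)=\Gamma_p(x)e^{-\Gamma_p'(0)x}$ defines an overconvergent Frobenius structure of $L$ over $R_D[1/p]$. It is defined over $R_D$ if and only if $p\ge n$.
\end{theorem}

The irreducibility was conjectured in \cite{BV}, which reports a verification for $n\le30$. We do not prove the zeta value conjecture for Calabi--Yau operators that have no toric description as above.

The first computation of such constants is Shapiro's, for the quintic \cite{Sh}. Kedlaya \cite{Ked} and Asakura and Hagihara \cite{AH} treat hypergeometric equations with $p$-integral parameters, which for Theorem~\ref{simp} means $p\nmid n+1$. The new parts of that theorem are the primes dividing $n+1$ and the integrality criterion. The closest general result is due to Bai, Pomerleano and Seidel \cite{BPS}. For odd $p$ they show that the $p$-adic Gamma class gives an overconvergent Frobenius structure on the (irregular) quantum connection of a smooth toric Fano variety. Bai, Lee and Pomerleano \cite{BLP} construct a Frobenius structure over the Novikov ring for quantum connections of Calabi--Yau threefolds. For the existence of Frobenius structures on $A$-hypergeometric systems see \cite{LZ}, and for the complex Gamma class of toric complete intersections see \cite{Ir}.

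We let Dwork's exponential act on the cohomology valued Gamma series of \cite{St,BH}. This action is a product of one-variable actions, an idea used by Adolphson and Sperber \cite{AS}, and each factor produces $\Gamma_p$ as in Boyarsky's work \cite{Boy}. Two further steps remove the restrictions on $p$. We bound the reduction to a basis by the growth of solutions, so that good reduction is never needed (Lemma~\ref{over}). We then use the polarization to project onto $L$, which discards the solutions that behave badly at small primes (Lemma~\ref{proj}).

\section{Construction of the Frobenius structure}\label{sec2}

We write $\ord$ for the $p$-adic valuation, $\tau=p^{-1/(p-1)}$, and $|k|$ for the sum of the coordinates of a vector. We put $(y)_k=\Gamma(y+k)/\Gamma(y)$, so that $1/(1+y)_k=y(y-1)\cdots(y+k+1)$ for $k<0$. A locally analytic function is evaluated on nilpotent elements through its Taylor series.

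Let $a_1,\dots,a_M\in\Z^d$ be distinct vectors spanning $\R^d$, with $h(a_i)=1$ for an integral linear form $h$. Put $Ak=\sum k_ia_i$ and $C=A(\R_{\ge0}^M)$. Let $C_\Z$ and $C_\Z^\circ$ be the sets of lattice points in $C$ and in its interior. We consider
\[
F=\sum_{i=1}^Mc_it^{w_i}\x^{a_i},\qquad c_i\in\Q^\times,\quad w_i\in\Z.
\]
The function $\psi(u)=\min\{w\cdot\lambda:\lambda\ge0,\ A\lambda=u\}$ on $C$ is homogeneous and subadditive. We assume that $w$ is \emph{generic}: the minimum is always attained at a single point $\lambda(u)$. The supports of the $\lambda(u)$ are then the \emph{simplices} of a regular triangulation. A vector $\lambda\ge0$ has the form $\lambda(u)$ exactly when its support is a simplex. A maximal simplex $\sigma$ indexes a basis of $\R^d$, and the linear form $\psi_\sigma$ with $\psi_\sigma(a_i)=w_i$ for $i\in\sigma$ satisfies $\psi_\sigma(a_i)<w_i$ for $i\notin\sigma$. Hence $\psi_\sigma(u)\le\psi(u)$, with equality exactly when $\supp\lambda(u)\subset\sigma$.

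Let $\BB$ be the finite set of $\lambda\in[0,1)^M$ such that $\supp\lambda$ is a simplex and $A\lambda\in\Z^d$. Let $e$ be their least common denominator, and $K=\Q((t^{1/e}))$. For $\lambda\in\BB$, let $S_\lambda$ be the quotient of $\Q[\xi_1,\dots,\xi_M]$ by the relations
\[
\sum_i\xi_ia_i=0,\qquad \prod_{i\in J}\xi_i=0\quad\text{if $J\cup\supp\lambda$ is not a simplex.}
\]
These have no common zero except $0$, so $S=\bigoplus_\lambda S_\lambda$ is finite dimensional and the $\xi_i$ are nilpotent. For $u\in C_\Z$ write $\lambda(u)=\lambda+k$ with $\lambda\in\BB$ and $k\in\Z_{\ge0}^M$, and put $[u]=\xi^k\in S_\lambda$. These classes span $S$, which is graded by $\deg[u]=h(u)$. The product $\xi_i[u]$ equals $[u+a_i]$ if $\{i\}\cup\supp\lambda(u)$ is a simplex, and is $0$ otherwise. So the span $S^\circ$ of the $[u]$ with $u\in C_\Z^\circ$ is stable under all $\xi_i$.

Put $H=\sum w_i\xi_i$. For $u\in C_\Z$ define $I_u=(I_u^\lambda)_{\lambda\in\BB}$ by
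\begin{equation}\label{series}
I_u^\lambda(t,\xi)=\sum_{k\in\Z^M,\ A(k-\lambda)=-u}t^{H+w\cdot(k-\lambda)}\prod_{i=1}^M\frac{(-c_i)^{k_i}}{(1-\lambda_i+\xi_i)_{k_i}},
\end{equation}
with coefficients in $S_\lambda$.

\begin{lemma}\label{basic}
The series $I_u$ lies in $t^HS\otimes K$ and has the following properties.
\begin{itemize}
\item[(i)] A nonzero term containing $t^{H+\nu}$ has $\max_i|k_i|=O(1+h(u)+|\nu|)$.
\item[(ii)] $I_u=t^{H-\psi(u)}\big(\epsilon_u[u]+\text{classes of lower degree}+O(t^{1/e})\big)$ with $\epsilon_u\in\Q^\times$.
\item[(iii)] If $u\in C_\Z^\circ$, all coefficients of $I_u$ lie in $S^\circ$.
\item[(iv)] Multiplying each term of $I_u$ by $k_i-\lambda_i+\xi_i$ gives $-c_it^{w_i}I_{u+a_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a nonzero term, and put $\kappa=k-\lambda$ and $\nu=w\cdot\kappa$. The term is divisible by $\xi_i$ whenever $k_i<0$ and $\lambda_i=0$. So $J=\{i:k_i<0\}\cup\supp\lambda$ lies in a maximal simplex $\sigma$, and
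\[
\nu+\psi_\sigma(u)=\sum_{i\notin\sigma}(w_i-\psi_\sigma(a_i))k_i
\]
is a sum of nonnegative terms. This bounds the $k_i$ with $i\notin\sigma$, and $A\kappa=-u$ determines the others. This gives (i). It also gives $\nu\ge-\psi(u)$, with equality only for $\kappa=-\lambda(u)$, and (ii) follows.

The term is a multiple of a class $[u']$ with $\supp\lambda(u')=J$. If $u$ is interior, so is $\sum_{\kappa_i<0}|\kappa_i|a_i\in u+C$. Then the $a_i$ with $i\in J$ lie in no common proper face, so $u'$ is interior. This proves (iii). Part (iv) follows from $(k+y)/(1+y)_k=1/(1+y)_{k-1}$.
\end{proof}

For an integral linear form $\mu$ put $F_\mu=\sum\mu(a_i)c_it^{w_i}\x^{a_i}$. Let $V$ be the quotient of the vector space $\Q(t)[C_\Z]$ by the relations $F_\mu\x^u=\mu(u)\x^u$. It is a differential module with $\theta\x^u=-(\theta F)\x^u$. By (iv), the rule $\Phi(\x^u)=I_u$ defines a map on $V$ that commutes with $\theta$. Let $V^\circ$ be the submodule spanned by the $\x^u$ with $u\in C_\Z^\circ$. Choose $u_1,\dots,u_\rho\in C_\Z$ so that the $[u_j]$ form a basis of $S$ and the interior ones form a basis of $S^\circ$.

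Call a family $q_u\in\Q(t)$ \emph{moderate} if each $q_u$ is a polynomial of degree $O(1+h(u))$, with integer coefficients, in a fixed finite set of rational functions. A fixed $\Q(t)$-linear combination of moderate families is moderate.

\begin{lemma}\label{reduce}
The $\x^{u_j}$ form a basis of $V$, the interior ones form a basis of $V^\circ$, and $\Phi$ induces an isomorphism $V\otimes K\cong t^HS\otimes K$. In $V$ we have $\x^u=\sum_{h(u_j)\le h(u)}q_{u,j}\x^{u_j}$ with moderate $q_{u,j}$. The $F_\mu$ generate an ideal of finite codimension in $\Q(t)[C_\Z]$.
\end{lemma}

\begin{proof}
We claim that the degree $k$ part of $\Q(t)[C_\Z]$ is spanned by the $\x^{u_j}$ and the $F_\mu\x^v$ of degree $k$. This can be checked over $K$, in the basis $X_u=c^{\lfloor\lambda(u)\rfloor}t^{\psi(u)}\x^u$. The product $c_it^{w_i}\x^{a_i}X_v$ equals $X_{v+a_i}$ if $\{i\}\cup\supp\lambda(v)$ is a simplex, and is $O(t^{1/e})X_{v+a_i}$ otherwise. So at $t=0$ the $F_\mu X_v$ become the linear relations that define $S$. The claim therefore holds at $t=0$, and hence over $K$. It implies the last assertion of the lemma.

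Take $k_0>\max h(u_j)$. As $C_\Z$ is finitely generated, there is $k_1$ such that every $u$ with $h(u)>k_1$ is a sum $u'+u''$ in $C_\Z$ with $k_0\le h(u')\le k_1$. Fix one expression as in the claim for each monomial of degree at most $k_1$. Multiplication by $\x^{u''}$ gives an expression for every other monomial, using the same finite set of coefficients. The relations of $V$ now lower the degree by one, and iteration gives moderate $q_{u,j}$.

By Lemma~\ref{basic}(ii) the $I_{u_j}$ form a $K$-basis of $t^HS\otimes K$. Together with Lemma~\ref{basic}(iii), this proves the remaining assertions.
\end{proof}

For the rest of this section the $c_i$ are $p$-adic units.

\begin{lemma}\label{growth}
If $\lambda\in\BB\cap\Z_p^M$, the coefficient of every term of $I_u^\lambda$ containing $t^{H+\nu}$ has norm at most
\begin{equation}\label{bound}
\tau^{h(u)}(2+h(u)+|\nu|)^{O(1)}.
\end{equation}
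\end{lemma}

\begin{proof}
Apart from a possible factor $\xi_i$, the symbol $1/(1-\lambda_i+\xi_i)_{k_i}$ is a product of factors $(j-\lambda_i)^{\pm1}(1+\xi_i/(j-\lambda_i))^{\pm1}$ over consecutive integers $j$. Here $\ord(j-\lambda_i)=O(\log(2+|k_i|))$. As $\xi_i$ is nilpotent, the product of the second factors has norm at most $(2+|k_i|)^{O(1)}$. Counting residue classes modulo powers of $p$ shows that the product of the first factors has valuation $-k_i/(p-1)+O(\log(2+|k_i|))$. Now use $\sum k_i=|\lambda|-h(u)$ and Lemma~\ref{basic}(i).
\end{proof}

For $c\in\Z_p$ write $\exp(-c(z+z^p/p))=\sum_{j\ge0}b_j(c)z^j$. Dwork's estimate, which holds for all $p$, is
\begin{equation}\label{dwork}
|b_j(c)|_p\le\tau^{-j}p^{-\delta j},\qquad \delta=(p-1)/p^2.
\end{equation}
For $c=-1$ it follows by writing the series as the Artin--Hasse exponential times $\prod_{i\ge2}\exp(-z^{p^i}/p^i)$. It extends to negative integers $c$ by taking powers, and to $\Z_p$ by continuity.

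\begin{lemma}\label{onevar}
Let $c\in\Z_p^\times$, $0\le s<p$ and $k\in\Z$. Suppose $y'\in\Z_p$ is not a negative integer, and put $y=py'+s$. Then
\[
\sum_{l\le(k+s)/p}b_{k+s-pl}(c)\frac{(c/p)^l}{(1+y')_l}=-\frac{c^s(c^{p-1})^{y'}}{\Gamma_p(1+y)}\cdot\frac{(-c)^k}{(1+y)_k}.
\]
The same identity holds for the Taylor series at $y'$, the left side being expanded term by term.
\end{lemma}

\begin{proof}
First let $y'$ be a positive integer. The left side is the coefficient of $z^{k+y}$ in
\[
\exp(-c(z+z^p/p))\cdot y'!\,(p/c)^{y'}\exp(cz^p/p)=y'!\,(p/c)^{y'}\exp(-cz).
\]
The identity follows from $\Gamma_p(1+y)=(-1)^{y+1}y!/(p^{y'}y'!)$.

In general, by \eqref{dwork}, the term with $l=-j<0$ is $\binom{y'}j$ times a constant of norm $O(jp^{-\delta pj})$. On discs in $\C_p$ of radius $p^{-a}$ centred in $\Z_p$ one has $|\binom{y'}j|_p\le\tau^{-j/p^a}$, see \cite{Am}. So the sum converges uniformly on a small disc about $y'$. Both sides are analytic on such a disc, and they agree at the positive integers in it.
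\end{proof}

Define Laurent polynomials
\[
B_a(t)=\sum_{j\in\Z_{\ge0}^M,\ Aj=a}t^{w\cdot j}\prod_ib_{j_i}(c_i).
\]
They vanish for $a\notin C$. The exponents of $B_a$ lie between $\psi(a)$ and $O(h(a))$. Since $|p|_p=\tau^{p-1}$, estimate \eqref{dwork} gives, for fixed $v$, the Gauss norm bound
\begin{equation}\label{decay}
\big|p^{h(u)}B_{pu-v}\big|_p\,\tau^{h(u)}=O(p^{-\delta ph(u)}).
\end{equation}

\begin{proposition}\label{identity}
Let $\lambda'\in\BB\cap\Z_p^M$, and write $p\lambda'=\lambda+s$ with $\lambda\in\BB$ and $s\in\Z^M$. Then $S_\lambda=S_{\lambda'}$ as rings, and for $v\in C_\Z$ we have, coefficient by coefficient,
\begin{equation}\label{key}
\sum_{u\in C_\Z}(-p)^{h(u)}B_{pu-v}(t)\,I_u^{\lambda'}(t^p,\xi/p)=G_{\lambda'}\,I_v^\lambda(t,\xi),
\end{equation}
where
\[
G_{\lambda'}=(-p)^{|\lambda'|}\prod_{i=1}^M\frac{-c_i^{s_i}(c_i^{p-1})^{\xi_i/p-\lambda_i'}}{\Gamma_p(1-\lambda_i+\xi_i)}.
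\]
If $v$ is interior, only interior $u$ contribute. If all $c_i=\pm1$, then $G_0=\prod_i\Gamma_p(\xi_i)^{-1}$.
\end{proposition}

\begin{proof}
The rings agree because $\supp\lambda=\supp\lambda'$. Take the product over $i$ of the identities of Lemma~\ref{onevar} with $y_i'=\xi_i/p-\lambda_i'$ and $y_i=\xi_i-\lambda_i$. Multiply by $t^{H+w\cdot(k-\lambda)}$ and sum over all $k$ with $A(k-\lambda)=-v$. The right side becomes $(-p)^{-|\lambda'|}G_{\lambda'}I_v^\lambda$.

On the left put $j=k+s-pl\ge0$ and $u=-A(l-\lambda')$. The condition on $k$ becomes $Aj=pu-v$, and in particular $pu\in v+C$. Moreover
\[
\prod_i(c_i/p)^{l_i}=(-p)^{h(u)-|\lambda'|}\prod_i(-c_i)^{l_i}.
\]
Grouping the terms by $u$ gives \eqref{key}. To justify the regrouping, fix a power of $t$. Each $u$ contributes finitely many terms, and their norms tend to $0$ as $h(u)\to\infty$, by \eqref{bound} and \eqref{decay}. The last assertion uses $\Gamma_p(1+y)=-\Gamma_p(y)$ on $p\Z_p$.
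\end{proof}

\begin{lemma}\label{over}
Let $u$ run through $C_\Z$ or through $C_\Z^\circ$, and fix $v$ in the same set. Suppose that vectors $Z_u,Y_1,\dots,Y_g\in K^g$ satisfy $Z_u=\sum_jq_{u,j}Y_j$ with moderate $q_{u,j}$. Assume that
\begin{itemize}
\item $Z_u=O(t^{-\psi(u)})$, and its coefficient of $t^\nu$ is bounded by \eqref{bound};
\item the $p$-adic norms of the coefficients of the $Y_j$ grow at most polynomially;
\item $W=\det(Y_1,\dots,Y_g)\ne0$ and $\theta W/W\in\Q(t)$.
\end{itemize}
Then the terms of
\begin{equation}\label{sum}
\sum_u(-p)^{h(u)}B_{pu-v}(t)\,q_{u,j}(t^p)
\end{equation}
have poles of bounded order at $0$, and the sum converges coefficientwise to an overconvergent series. If all poles of the $q_{u,j}$ outside $\{0,\infty\}$ are zeros of some $D\in1+t\Z[t]$, the sum lies in $R_D[1/p,1/t]$.
\end{lemma}

\begin{proof}
The series $W$ is a power $t^{\nu_0}$ times a power series in $t$ that converges for $|t|_p<1$. Its zeros in that disc are poles of $\theta W/W$, so they are finite in number. By Weierstrass preparation, $W=t^{\nu_0}QW_1$, where $Q\in\Q_p[t]$, $W_1(0)=1$, and $W_1$ has no zeros in the disc. The Newton polygon then shows that $W_1\in1+t\Z_p[[t]]$.

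By Cramer's rule, $Qq_{u,j}=t^{-\nu_0}W_1^{-1}\det(Y_1,\dots,Z_u,\dots,Y_g)$. So $Qq_{u,j}=O(t^{-\psi(u)-O(1)})$, and its coefficients obey \eqref{bound}. In particular this rational function has no poles in $0<|t|_p<1$. As the family is moderate, there is $D_1\in1+t\Z_p[t]$, independent of $u$, such that
\[
P_u=D_1^{h(u)+1}Qq_{u,j}
\]
is a Laurent polynomial with exponents $O(1+h(u))$. Its coefficients also obey \eqref{bound}. Hence its Gauss norm is at most $\tau^{h(u)}(2+h(u))^{O(1)}$.

After multiplication by $Q(t^p)$, the general term of \eqref{sum} becomes
\[
(-p)^{h(u)}B_{pu-v}(t)P_u(t^p)\big/D_1(t^p)^{h(u)+1}.
\]
The numerator has degree $O(1+h(u))$, and its norm decreases exponentially by \eqref{decay}. Its order at $0$ is bounded below, because $\psi(pu-v)-p\psi(u)\ge-\psi(v)$. This proves overconvergence.

Under the last hypothesis, the terms of \eqref{sum} lie in $t^{-a}\Q_p[t,1/D(t^p)]$ for a fixed $a$. They tend to $0$ in the Gauss norm, which is multiplicative. Since $D(t^p)\equiv D^p\pmod p$ is a unit of $R_D$, the assertion follows.
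\end{proof}

\begin{theorem}\label{general}
Let $w$ be generic. Let $p\nmid e$ be a prime at which the $c_i$ are units. There is an invertible matrix $(A_{ij})$ of overconvergent series such that
\[
\sum_{j=1}^\rho A_{ij}(t)\,I_{u_j}^{\lambda'}(t^p,\xi/p)=G_{\lambda'}\,I_{u_i}^{\lambda}(t,\xi)
\]
for all $i$ and all $\lambda'\in\BB$, where $\lambda$ is the fractional part of $p\lambda'$. For a unimodular triangulation and $c_i=\pm1$ this holds for every prime, and the constant is $\prod_i\Gamma_p(\xi_i)^{-1}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{over} with $Z_u=t^{-H}I_u$, $Y_j=Z_{u_j}$ and $v=u_i$. Its hypotheses hold by Lemmas~\ref{basic}--\ref{growth}, and $\theta W/W$ is the trace of the connection matrix of $V$. Let $A_{ij}$ be the sum \eqref{sum}, and substitute $I_u=\sum q_{u,j}I_{u_j}$ in \eqref{key}. The matrix is invertible because $\lambda'\mapsto\lambda$ permutes $\BB$ and each $G_{\lambda'}$ is a unit.
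\end{proof}

\section{The Calabi--Yau case}\label{sec3}

Here we prove Theorem~\ref{main}. We apply Section~\ref{sec2} with $d=r+m$. For $i\in J_j$ take $a_i=(\mathbf e_j,v_i)$, with $c_i=-1$ and weight $w_i$. Add the vectors $a_{\ell+j}=(\mathbf e_j,0)$, with $c_{\ell+j}=1$ and weight $0$. The form $h$ is the sum of the first $r$ coordinates.

Among the expressions $v=\sum\lambda_iv_i$ with $\lambda_i\ge0$, the one supported on a cone of the fan minimizes each $\sum_{i\in J_j}\lambda_i$, because $E_j$ is nef. It is the unique minimizer of $\sum w_i\lambda_i$, because $H$ is ample. Hence $w$ is generic and
\[
C=\{(k,v):k_j\ge\varphi_j(v)\text{ for all }j\}.
\]
The simplices are the sets whose intersection with $\{1,\dots,\ell\}$ spans a cone of the fan. It follows that $S_0=H^*(\PP,\Q)$, with $\xi_{\ell+j}=-E_j$, and that $G_0=G$. By (b), every $u\in C_\Z^\circ$ has $h(u)\ge r$, with equality only for $\beta=(1,\dots,1,0)$. Put $\omega=\x^\beta$. Then
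\[
I_\beta=t^H(E+O(t^{1/e})).
\]
Nef classes on $\PP$ are semiample, so $E$ is represented by a nonzero effective $\Q$-cycle. Therefore $\int_\PP EH^{n-1}>0$.

We use two results of Hodge theory. By the last assertion of Lemma~\ref{reduce}, for all but finitely many $t$ the equation $F=0$ defines a nondegenerate hypersurface in a torus of dimension $d-1$. Let $V_k^\circ$ be the intersection of $V^\circ$ with the span of all $\x^u$ with $h(u)\le k$.
\begin{itemize}
\item By Batyrev's theorem \cite{Bat} (see also \cite{St} and \cite[\S\S3--4]{KM}), $V^\circ$ is the Gauss--Manin connection on the weight $d-2$ part of the primitive middle cohomology of these hypersurfaces. This is a polarizable variation of Hodge structure, with Hodge filtration $\mathrm{Fil}^{d-1-k}=V_k^\circ$. So $V^\circ\otimes\C(t)$ has a nondegenerate horizontal pairing with $(V_k^\circ)^\perp=V_{d-1-k}^\circ$.
\item By Deligne's theorem \cite[Proposition 1.13]{Del}, a polarizable complex variation on an algebraic curve is a direct sum of variations $\mathcal S_i\otimes W_i$, where $\mathcal S_i$ has irreducible monodromy and $W_i$ is a constant Hodge structure.
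\end{itemize}

By Lemma~\ref{reduce}, $V_k^\circ$ has as a basis the interior $\x^{u_j}$ with $h(u_j)\le k$. So $V_{r-1}^\circ=0$ and $V_r^\circ=\Q(t)\omega$. The smallest step of the Hodge filtration is thus a line, and it lies in $\mathcal S_i\otimes W'$ for one $i$ and one line $W'\subset W_i$. Hence
\[
\sN=\C(t)[\theta]\,\omega
\]
is a simple differential module.

By duality, $V^\circ=V_m^\circ$, and $\omega^\perp=V_{m-1}^\circ$ has codimension one. Hence $S^\circ$ lives in degrees $r,\dots,m$, and its part of degree $m$ is spanned by $EH^{n-1}\in S_0$. Extend $\int_\PP$ from that part to $S^\circ$ by zero in lower degrees, and define
\[
\varpi:S^\circ\to\Q[x]/(x^n),\qquad \varpi(a)=\sum_{j=0}^{n-1}x^j\,\frac{\int aH^{n-1-j}}{\int EH^{n-1}}.
\]
Then $\varpi(E)=1$ and $\varpi(Ha)=x\varpi(a)$. Classes of degree $r+j$ go to $\Q x^j$. Moreover $\varpi$ kills $S^\circ\cap S_\lambda$ for every $\lambda\ne0$. We apply $\varpi$ to series termwise, replacing $t^H$ by $t^x$.

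\begin{lemma}\label{order}
The operator $L$ is irreducible of order at least $n$, and it is of MUM type exactly when its order is $n$. In that case $\varpi(I_\beta)=I(t,x)$ and $I_\beta=I(t,H)E$.
\end{lemma}

\begin{proof}
By the proof of Lemma~\ref{basic}(iii), a nonzero term of $I_\beta^0$ has all $k_{\ell+j}<0$, so it is divisible by $E$. If also $k_i<0$ for some $i\le\ell$, it has no component of degree $r$. In the remaining terms $k_{\ell+j}=-1-\sum_{i\in J_j}k_i$, and their components of degree $r$ add up to $y_0E$. So $\varpi(I_\beta)\equiv y_0\pmod x$. As $\sN$ is simple, $L$ is the minimal operator of $\omega$, and it is irreducible.

The series $\theta^j\varpi(I_\beta)=t^x(x^j+O(t))$ with $j<n$ are linearly independent, so the order is at least $n$. If it equals $n$, then $\theta^n\varpi(I_\beta)=t^xO(t)$ shows that $L$ is of MUM type.

Conversely, let $L$ be of MUM type, of some order $n'\ge n$, with standard solution $I$. Since $H^nE=0$, the difference $I_\beta-I(t,H)E$ is a well defined solution of the form $t^HO(t^{1/e})$. It vanishes, because $(\nu+H)^{n'}$ is invertible for $\nu>0$. So all $\theta^jI_\beta$ have coefficients in the $n$-dimensional space $\Q[H]E$. Lemma~\ref{reduce} now gives $n'\le n$.
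\end{proof}

From now on $L$ has order $n$.

\begin{lemma}\label{proj}
For $u\in C_\Z^\circ$ we have $\varpi(I_u)=\sum_{j<n}\tilde q_{u,j}\,\theta^jI$ with moderate $\tilde q_{u,j}\in\Q(t)$. Moreover $\tilde q_{u,j}=0$ for $j>h(u)-r$.
\end{lemma}

\begin{proof}
Extend the constants to $\C$. We first show that $\varpi\Phi(\sN^\perp)=0$. The subspace $T=t^{-H}\Phi(\sN^\perp\otimes K)$ of $S^\circ\otimes K$ is $t$-adically closed and stable under $\theta+H$. Let $\eta=\sum_{\nu\ge0}\eta_\nu t^\nu\in T$. As $H$ is nilpotent, for every $\nu_0$ there is a polynomial $P$ with $P(H)=1$ and $P(\nu+H)=0$ for all $\nu\in\frac1e\Z\cap(0,\nu_0)$. Then $P(\theta+H)\eta=\eta_0+O(t^{\nu_0})$, so $\eta_0\in T$. Subtracting $\eta_0$ and repeating shows that $T$ is spanned by its constant vectors. These form an $H$-stable space.

Since $\sN^\perp\subset V_{m-1}^\circ$, a constant vector $a\in T$ is a $K$-linear combination of the series $t^{\psi(u_j)-H}I_{u_j}$ with $h(u_j)<m$. By Lemma~\ref{basic}(ii), their values at $t=0$ are linearly independent and have degree less than $m$. So the coefficients of the combination have no pole, and setting $t=0$ gives $\int a=0$. The same holds for each $H^ia$. Hence $\varpi(a)=0$, as required.

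Now $\varpi\Phi(\omega)\ne0$ and $\sN$ is simple, so $\sN\cap\sN^\perp=0$ and $V^\circ=\sN\oplus\sN^\perp$. Write the $\sN$-component of $\x^u$ as $\sum_{j<n}\tilde q_{u,j}\theta^j\omega$. This gives the stated formula. The formula shows that $\tilde q_{u,j}\in\C(t)\cap\Q((t))=\Q(t)$. The family is moderate by Lemma~\ref{reduce}.

Finally let $h(u)\le m$. Then $\x^u$, and hence its $\sN$-component, is orthogonal to $\theta^i\omega\in V_{r+i}^\circ$ for $i<m-h(u)$. The pairing is nondegenerate on $\sN$, so these conditions cut out a subspace of dimension $h(u)-r+1$. It contains the $\theta^j\omega$ with $j\le h(u)-r$, so they span it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first two assertions are in Lemma~\ref{order}. Apply Lemma~\ref{over} with $Z_u=t^{-x}\varpi(I_u)$, the vectors $t^{-x}\theta^jI$ for $j<n$, and $v=\beta$. Only the components $I_u^0$ enter, so Lemma~\ref{growth} applies for every prime. Therefore the series
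\begin{equation}\label{Aj}
A_j(t)=p^{-r-j}\sum_{u\in C_\Z^\circ}(-p)^{h(u)}B_{pu-\beta}(t)\,\tilde q_{u,j}(t^p)
\end{equation}
are overconvergent.

Apply $\varpi$ to \eqref{key} with $\lambda'=0$ and $v=\beta$. Under $\varpi$, the substitution $\xi\mapsto\xi/p$ becomes $x\mapsto x/p$ followed by multiplication by $p^{-r}$. So the left side becomes $\sum_jA_j\theta^j(I(t^p,x/p))$. Since $I_\beta=I(t,H)E$, the right side becomes $\varpi(GE)I(t,x)$. This is \eqref{frob} with the stated constants, and it forces $A_j\in\Q_p[[t]]$.

It remains to prove integrality for large $p$. As the $\tilde q_{u,j}$ are moderate, there is $D\in\Z[t]$ with $D(0)\ne0$ such that they all lie in $\Z[t^{\pm1},1/D]$. Let $p>3m$ and $p\nmid D(0)$. By \eqref{dwork}, $\ord b_j(c)\ge-3j/p^2$. So the coefficients of $p^{h(u)}B_{pu-\beta}$ have valuation at least
\[
h(u)-\lfloor3h(u)/p\rfloor\ge\min(h(u),m).
\]
This is at least $r+j$ whenever $\tilde q_{u,j}\ne0$. Hence $A_j\in R_D[1/t]\cap\Q_p[[t]]=R_D$.
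\end{proof}

\section{The simplicial example}\label{sec4}

We now prove Theorem~\ref{simp}. Put $N=n+1$, and take $\PP=\PP^n$, $r=1$ and all $w_i=1$. Then $E=H$, $\xi_i=H/N$, and
\[
I(t,x)=\sum_{k\ge0}g_k(x)t^{Nk+x},\qquad g_k(x)=\frac{(1+x)_{Nk}}{(1+x/N)_k^N}.
\]
The operator $L$ annihilates this series, so Theorem~\ref{main} gives an overconvergent Frobenius structure with the stated $\alpha$. Every $u\in C_\Z^\circ$ is $\beta$ plus a sum of vectors $a_i$. Lemma~\ref{basic}(iv) then shows that $\varpi(I_u)\in\Q[t^{\pm1}][\theta]I$. So the poles of the $\tilde q_{u,j}$ outside $\{0,\infty\}$ are zeros of $D$, and Lemma~\ref{over} gives $A_j\in R_D[1/p]$.

We have $R_D[1/p]\cap\Z_p[[t]]=R_D$. Thus $\sA$ is defined over $R_D$ if and only if
\begin{equation}\label{lattice}
\alpha(x)I\in\Lambda:=\sum_{j<n}\Z_p[[t]]\,\theta^jY,\qquad Y=I(t^p,x/p).
\end{equation}
In that case we call $\sA$ \emph{integral}. The module $\Lambda$ is closed under coefficientwise limits, and the leading coefficient of any of its elements lies in $\Z_p[x]/(x^n)$. If $\sA$ is integral, then $\alpha$ and $x\alpha'/\alpha$ are integral modulo $x^n$.

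Recall that $\zeta_p(k)$ is the limit of $-(1-p^{i-1})B_i/i$ along $i=1-k+(p-1)p^a$, where $B_i$ here denotes a Bernoulli number. For odd $k\ge3$, the von Staudt--Clausen theorem gives
\begin{equation}\label{staudt}
\ord\zeta_p(k)=-1-\ord(k-1)\ \text{ if }(p-1)\mid(k-1),\qquad \ord\zeta_p(k)\ge-\ord(k-1)\ \text{ otherwise.}
\end{equation}

For a locally analytic function $P(X)$ on $pN\Z_p$, let $P(\theta)$ multiply $t^{pNk+x}$ by $P(pNk+x)$. We regard $\alpha(X)=\Gamma_p(X)/\Gamma_p(X/N)^N$ as such a function.

\begin{lemma}\label{inforder}
We have $\alpha(x)I=\sum_{s=0}^{p-1}t^{Ns}(\alpha g_s)(\theta)Y$. If $P$ lies in the ideal $(p,X)^k$ of $\Z_p[[X]]$, where $k\ge0$, then $P(\theta)Y\in p^{\max(0,k-n+1)}\Lambda$.
\end{lemma}

\begin{proof}
The functional equation of $\Gamma_p$ gives
\begin{equation}\label{poch}
(1+z)_{pk}=(-1)^{pk}p^k(1+z/p)_k\,\Gamma_p(z+pk)/\Gamma_p(z)\qquad(z\in p\Z_p).
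\end{equation}
Hence $\alpha(x)g_{pk+s}(x)=(\alpha g_s)(pNk+x)\,g_k(x/p)$, which is the first assertion. Next,
\begin{equation}\label{eqY}
\theta^nY=N^Nt^{pN}(\theta+p)\cdots(\theta+np)Y.
\end{equation}
So $\sum_{j<n}\Z_p[[t^p]](\theta/p)^jY$ is stable under $\theta/p$. This gives $\theta^kY\in p^{\max(0,k-n+1)}\Lambda$, and the second assertion follows.
\end{proof}

\begin{lemma}\label{gauss}
If $p\nmid N$, then $\alpha(X)=(N^{p-1})^{X/p}U(X)$ on $p\Z_p$, where $U\in1+X\Z_p[[X]]$.
\end{lemma}

\begin{proof}
Put $y=X/N$ and
\[
U=\prod_{i=1}^n\frac{\Gamma_p(y+i/N)}{\Gamma_p(y)\Gamma_p(i/N)}.
\]
The identity is then the multiplication formula for $\Gamma_p$. Indeed, it holds at $y=0$, and both sides acquire the same factor under $y\mapsto y+p$. For a positive integer $a$ and $y\in p\Z_p$,
\[
\frac{\Gamma_p(y+a)}{\Gamma_p(y)\Gamma_p(a)}=\prod_{0<j<a,\ p\nmid j}(1+y/j).
\]
Let $a$ tend to $i/N$, and use the compactness of $1+y\Z_p[[y]]$.
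\end{proof}

\begin{proof}[Proof of Theorem~\ref{simp}]
Only the integrality criterion remains. In the first three cases $p\nmid N$. Then $g_s\in\Z_p[[X]]$ for $s<p$, and we put $\kappa=p^{-1}\log N^{p-1}$.

\emph{Case 1: $N^{p-1}\equiv1\pmod{p^2}$.} Here $(N^{p-1})^{X/p}=e^{\kappa X}$ with $\kappa\in p\Z_p$. So $\alpha\in\Z_p[[X]]$, and $\sA$ is integral by Lemma~\ref{inforder}.

\emph{Case 2: $p\nmid N$ and $p\ge n$.} With $q=(N^{p-1}-1)/p$ we have
\[
(N^{p-1})^{X/p}=\sum_{k\ge0}\frac{q^k}{k!}X(X-p)\cdots(X-(k-1)p).
\]
As in Lemma~\ref{onevar}, Taylor series may be taken term by term. The $k$th term lies in $(p,X)^k/k!$, and $\ord k!\le\max(0,k-p+1)\le\max(0,k-n+1)$. So $\sA$ is integral by Lemma~\ref{inforder}.

\emph{Case 3: $p\nmid N$, $p<n$ and $N^{p-1}\not\equiv1\pmod{p^2}$.} For odd $p$ the number $\kappa$ is a unit. Then $e^{\kappa x}$ is not integral modulo $x^{p+1}$, and neither is $\alpha=e^{\kappa x}U$.

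For $p=2$ we have $N\equiv3\pmod4$ and $n\ge6$. Now $\alpha=(-1)^{X/2}U_1$ with $U_1=e^{\kappa X}U\in1+X\Z_2[[X]]$. The series $\sum_st^{Ns}(U_1g_s)(\theta)Y$ lies in $\Lambda$. Its difference from $\alpha(x)I$ has the leading term
\[
2U_1(x+2N)\,g_1(x/2)\,t^{2N+x}.
\]
The factor $U_1(x+2N)$ is a unit of $\Z_2[[x]]$, and $g_1(x)\equiv x^{n/2}(1+x)^{-n/2}\pmod2$. So the coefficient of $x^{n/2}$ in $2g_1(x/2)$ has valuation $1-n/2<0$, and $\sA$ is not integral.

\emph{Case 4: $p\mid N$ and $n\ge4$.} Let $k=p$ for odd $p$, and $k=3$ for $p=2$. The coefficient of $x^k$ in $x\alpha'/\alpha$ is $-\zeta_p(k)(1-N^{1-k})$, which is not in $\Z_p$ by \eqref{staudt}. So $\sA$ is not integral if $k<n$.

Otherwise $N=p\ge5$. If $\sA$ were integral, the coefficient of $t^{N+x}$ in \eqref{frob} would show that $g_1$ is integral modulo $x^n$. But $g_1$ is a unit of $\Z_p[[x]]$ times $p(1+x/p)^{1-p}$, and the coefficient of $x^3$ in the latter series has valuation $-1$.

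\emph{Case 5: $p\mid N$ and $n\le3$.} Here $(n,p)$ is $(2,3)$ or $(3,2)$. Put $T=X/(pN)$, $\vartheta=\theta/(pN)$ and $\Lambda_1=\sum_{j<n}\Z_p[[t^{pN}]]\vartheta^jY$. Equation \eqref{eqY} becomes
\[
\vartheta^nY=Nt^{pN}(N\vartheta+1)\cdots(N\vartheta+n)Y.
\]
So $\Lambda_1$ is stable under $\vartheta$, and $\vartheta^nY$ lies in $3\Lambda_1$, respectively $8\Lambda_1$. Also $\Lambda$ contains $9\Lambda_1$, respectively $64\Lambda_1$. Hence $P(\theta)Y\in\Lambda$ for all $P\in p^nT^n\Z_p\langle T\rangle$, where $\Z_p\langle T\rangle$ is the $p$-adic completion of $\Z_p[T]$.

By \eqref{loggamma} and \eqref{staudt}, the coefficient of $T^k$ in $\log\alpha$, for odd $k\ge3$, has valuation at least $k+\ord N-1-\ord(k(k-1))\ge n$. The other coefficients vanish. The values of $\alpha$ are $1$ modulo $3$, respectively modulo $8$. So $\alpha=\exp\log\alpha\in1+p^nT^3\Z_p\langle T\rangle$.

Since $g_s\in\Z_p[[pT]]$ for $s<p$, it remains to check that $g_s(X)$ is integral modulo $X^n$. For $(n,p)=(2,3)$ this holds because $g_1,g_2\in3\Z_3[[X/3]]$. For $(n,p)=(3,2)$ we have $g_1=24+26X+O(X^3)$. So $\sA$ is integral in both cases.
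\end{proof}

\section{The hyperoctahedral case}

For Theorem~\ref{hyper} we take $\PP=(\PP^1)^n$, $r=1$ and all $w_i=1$. Then $H^*(\PP,\Q)=\Q[\varepsilon_1,\dots,\varepsilon_n]/(\varepsilon_i^2)$ and $E=H=2\sum\varepsilon_i$. The operator $L$ has order $n$ and annihilates $y_0$. By Theorem~\ref{main} it is the minimal operator of $y_0$, and it is irreducible. Put $X=(X_1,\dots,X_n)$ and
\[
\mathcal G(X)=\frac{\Gamma_p(2\sum X_i)}{\prod\Gamma_p(X_i)^2},\qquad g_k(X)=\frac{(1+2\sum X_i)_{2|k|}}{\prod(1+X_i)_{k_i}^2}\quad(k\in\Z_{\ge0}^n).
\]
Then $G=\mathcal G(\varepsilon)=\Gamma_p(H)e^{-\Gamma_p'(0)H}$. So Theorem~\ref{main} gives an overconvergent Frobenius structure with the stated $\alpha$. For a polynomial $P(X)$ define
\[
\langle P\rangle=\varpi\Big(H\sum_{k\in\Z_{\ge0}^n}P(k+\varepsilon)g_k(\varepsilon)t^{2|k|+H}\Big).
\]
By \eqref{series}, $\langle1\rangle=I$. The series $\langle P\rangle$ does not change when $P$ is symmetrized.

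\begin{lemma}\label{sym}
For $P\in\Q[X]$ we have $\langle P\rangle\in\Q[t][\theta]I$. If $p\ge n$ is odd and $P\in\Z_p[X]$ is symmetric of degree $k$, then $\langle P\rangle$ is the image of $I$ under an operator of order at most $k$ in $\Z_p[t][\theta]$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the operator $\theta(\theta-1)\circ t^2$. The definition of $g_k$ and the relations $\varepsilon_i^2=0$ give
\[
\theta\langle P\rangle=\Big\langle2P\sum X_i\Big\rangle,\qquad \langle X_i^2P(X)\rangle=\Theta\langle P(X+\mathbf e_i)\rangle.
\]
The second rule reduces each variable separately to degree at most one, in the same way for every $i$. Let $e_j$ be the elementary symmetric polynomials, and put $Z_j=\langle e_j\rangle$. For symmetric $P\in\Z[X]$ we obtain $\langle P\rangle=\sum_jP_j(\Theta)Z_j$, with integer polynomials $P_j$ satisfying $2\deg P_j+j\le\deg P$.

The two rules also give, with $Z_{-1}=Z_{n+1}=0$,
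\[
\theta Z_j=2(j+1)Z_{j+1}+2(n-j+1)\Theta Z_{j-1}.
\]
For $j<n$ this writes $Z_j$ as an operator of order $j$ over $\Z[1/(2\cdot j!)][t]$ applied to $I$. For $j=n$ it says that $\theta$ kills $Z_n-2(\theta-1)t^2Z_{n-1}$. This series is $t^xO(t^2)$, because $He_n(\varepsilon)=0$, so it vanishes. Thus $Z_n$ needs no further denominator.
\end{proof}

By Lemma~\ref{basic}(iv), each $\varpi(I_u)$ is a power of $t$ times some $\langle P\rangle$. As in Section~\ref{sec4}, it follows that $A_j\in R_D[1/p]$, and that $\sA$ is defined over $R_D$ exactly when \eqref{lattice} holds.

\begin{lemma}\label{denom}
For odd $p$, the homogeneous part of degree $k$ of $\mathcal G(X)$ lies in $p^{-\max(0,k-p+1)}\Z_p[X]$. Moreover $\mathcal G(pX)\in\Z_p\langle X\rangle$, and this series represents the function $\mathcal G(pX)$ on $\Z_p^n$.
\end{lemma}

\begin{proof}
The series that obey the stated bounds form a ring containing $\Z_p[[X]]$. We have $\log\mathcal G=\sum_{k\ge3\text{ odd}}\gamma_k$, where
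\[
\gamma_k=-\frac{\zeta_p(k)}k\Big(\big(2\sum X_i\big)^k-2\sum X_i^k\Big).
\]
By \eqref{staudt}, $\gamma_k$ is integral for $k<p$. For $k\ge p$ we claim that $\ord\gamma_k\ge p-1-k$. For $k=p$ this holds because the bracket vanishes modulo $p$. For $k\ge p+2$ it holds because $\ord(k(k-1))\le k-p$.

Now $\exp(\sum_{k<p}\gamma_k)$ obeys the bounds, since $\ord j!\le\max(0,j-p+1)$. For $j\ge1$, the degree $k$ part of $(\sum_{i\ge p}\gamma_i)^j/j!$ has valuation at least $j(p-1)-k-\ord j!\ge p-1-k$, and it vanishes for $k<p$. This proves the first assertion. The second follows from $\log\mathcal G(pX)\in p^2\Z_p\langle X\rangle$ and the congruence $\Gamma_p\equiv1\pmod p$ on $p\Z_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyper}]
It remains to show that $\sA$ is integral exactly when $p\ge n$.

\emph{Case 1: $p\ge n$ and $p$ odd.} By \eqref{poch}, for $s\in\{0,\dots,p-1\}^n$ we have
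\[
\mathcal G(\varepsilon)g_{pk+s}(\varepsilon)=(\mathcal Gg_s)(pk+\varepsilon)\,g_k(\varepsilon/p).
\]
Therefore
\[
\alpha(x)I=\sum_\nu t^{2\nu}\big\langle P_\nu(pX)\big\rangle(t^p,x/p),\qquad P_\nu=\mathcal G\sum_{|s|=\nu}g_s.
\]
Each $P_\nu$ is symmetric. It obeys the bounds of Lemma~\ref{denom}, because $g_s\in\Z_p[[X]]$. Let $P\in\Z_p[X]$ be symmetric and homogeneous of degree $k$. By Lemma~\ref{sym} and division by $L$, the series $\langle P\rangle$ is a $\Z_p[[t]]$-combination of the $\theta^jI$ with $j\le\min(k,n-1)$. Hence $\langle P(pX)\rangle(t^p,x/p)\in p^{\max(0,k-n+1)}\Lambda$. Since $p\ge n$, summing over the homogeneous parts of the $P_\nu$ gives $\alpha(x)I\in\Lambda$.

\emph{Case 2: $p=n=2$.} Here $\alpha\equiv1\pmod{x^2}$ and $L=\theta^2-16t^2(\theta+1)^2$. So $I=\sum\tilde g_k(x)t^{2k+x}$ with $\tilde g_k=(1+x)_{2k}^2/(1+x/2)_k^4$. Put $\tilde\alpha(X)=\Gamma_2(X)^2/\Gamma_2(X/2)^4$, which is also $1$ modulo $X^2$. By \eqref{poch},
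\[
I=\tilde\alpha(\theta)Y+t^2(\tilde\alpha\tilde g_1)(\theta)Y.
\]
Put $T=X/4$. The values of $\tilde\alpha$ are $1$ modulo $8$, so \eqref{loggamma} and \eqref{staudt} give $\tilde\alpha\in1+8\Z_2\langle T\rangle$. Also $\tilde g_1=4(4T+1)^2/(2T+1)^2\in4\Z_2\langle T\rangle$. For $\vartheta=\theta/4$ we have $\vartheta^2Y=t^4(4\vartheta+2)^2Y$, whence $4\vartheta^kY\in\Lambda$ for all $k$. Thus $I\in\Lambda$.

\emph{Case 3: $p<n$ and $(n,p)\ne(3,2)$.} Take $k=p$ for odd $p$, and $k=3$ for $p=2$. Then $k<n$. The coefficient of $x^k$ in $x\alpha'/\alpha$ is $-\zeta_p(k)$, which is not in $\Z_p$ by \eqref{staudt}. So $\sA$ is not integral.

\emph{Case 4: $(n,p)=(3,2)$.} Here $\alpha\equiv1\pmod{x^3}$. Summing the $g_k(\varepsilon)$ with $|k|\le2$ gives
\[
I=t^x\Big(1+(6+7x)t^2+\big(90+\tfrac{261}2x+\tfrac{49}2x^2\big)t^4+\dots\Big),\qquad Y=t^x\Big(1+\big(6+\tfrac72x\big)t^4+\dots\Big).
\]
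Equation \eqref{frob} now gives $A_2=\frac{49}2t^4+O(t^6)$. So $\sA$ is not integral.
\end{proof}

\end{document}
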